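\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbf C}\newcommand{\Z}{\mathbf Z}\newcommand{\N}{\mathbf N}
\newcommand{\A}{\mathbf A}\newcommand{\p}{\mathbf P}\newcommand{\E}{\mathbf E}
\newcommand{\wt}{\widetilde}\newcommand{\ol}{\overline}\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}

\title{Liouville quantum gravity in every phase:\\
the metric and the surface determine each other}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Miller and Sheffield proved that the Brownian map determines the conformal structure of the $\sqrt{8/3}$-Liouville quantum gravity (LQG) sphere, and later work extended this to the subcritical phase. We treat the LQG metric for every $\xi>0$, including the critical and supercritical phases. For any coupling of two LQG surfaces, a.s.\ a map between them is an isometry if and only if it is a conformal or anticonformal change of coordinates. Moreover, every bi-Lipschitz map between subdomains is conformal or anticonformal, and it matches the two fields up to a function for which we give the sharp bound. We also show that the central charge is a quasisymmetric invariant and that LQG surfaces are locally quasisymmetrically rigid.
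\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

A Liouville quantum gravity (LQG) surface has two descriptions. One is a planar domain carrying a variant $h$ of the Gaussian free field (GFF), taken modulo changes of coordinates. The other is a metric space: for each $\xi>0$ there is a metric $D_h$, obtained by weighting Euclidean length by $e^{\xi h}$ and renormalizing \cite{DDDF,GMuniq,DG}. We show that the two descriptions carry the same information for every $\xi>0$.

The metric has a scaling exponent $Q=Q(\xi)>0$, and its \emph{central charge} is $25-6Q^2$. It is called \emph{subcritical}, \emph{critical} or \emph{supercritical} according to whether $Q>2$, $Q=2$ or $Q<2$. In the first two phases $Q=2/\gamma+\gamma/2$ with $\gamma\in(0,2]$. The Brownian map corresponds to $\gamma=\sqrt{8/3}$.

Earlier reconstructions of the conformal structure are confined to the subcritical phase, where one has an area measure and a metric which is bi-H\"older to the Euclidean one. The H\"older property fails at criticality \cite{DGcrit}. In the supercritical phase a dense set of \emph{singular points} lies at infinite distance from everything else, and no metric ball can be covered by finitely many smaller balls \cite{Pfe}. There is also no natural locally finite area measure \cite{BGS}. In that phase even the Euclidean topology has to be recovered from the metric.

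\subsection{Main results from previous papers}

\begin{theorem}[Miller and Sheffield \cite{MS}]\label{thm:MS}
The $\sqrt{8/3}$-LQG sphere, disk, cone and weight-$2$ wedge are a.s.\ determined by their metric measure space structure.
\end{theorem}

A surface and its mirror image are isometric, so such statements are understood up to reflection. Gwynne, Miller and Sheffield \cite{GMS} made the reconstruction explicit. Ang, Falconet and Sun extended it to all subcritical $\gamma$, and Gwynne and Sung removed the need for the measure.

\begin{theorem}[\cite{AFS,GS}]\label{thm:GS}
For $\gamma\in(0,2)$ and a whole-plane GFF $h$, the pointed metric space $(\C,0,D_h)$ a.s.\ determines $h$ up to rotation and scaling.
\end{theorem}

A homeomorphism $\phi\colon(Y,d)\to(\wt Y,\wt d)$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ with $\wt d(\phi x,\phi y)/\wt d(\phi x,\phi w)\le\eta(d(x,y)/d(x,w))$ for all distinct $x,y,w$. The work closest to ours is the following, which also gives a new proof that the Brownian sphere determines its conformal structure.

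\begin{theorem}[Miller and Tian \cite{MT}]\label{thm:MT}
Almost surely, the Brownian sphere has no nontrivial quasisymmetric automorphism, and it is not quasisymmetrically equivalent to an independent copy of itself.
\end{theorem}

In the other direction, subcritical changes of coordinates preserve the metric. This is due to Gwynne and Miller \cite{GMcov} for a fixed conformal map and to Devlin \cite{Dev} for all conformal maps at once. For $Q\le2$, Ding and Gwynne proved it for affine maps and stated the general case as an expectation \cite[Section 1.3]{DG}.

\subsection{Main results of the current paper}

A \emph{domain} is a connected open subset of $\C$. We call a random distribution $h$ on a domain $U$ \emph{GFF-like} if, for each open $W\Subset U$, the law of $h|_W$ is absolutely continuous with respect to that of a whole-plane GFF plus a random continuous function, restricted to $W$. This includes the usual embeddings of quantum spheres, disks, cones and wedges, away from the boundary and the marked points. We write $D=D_h$ for the infimum of the LQG lengths of paths in $U$, and $X\subseteq U$ for the set of nonsingular points. If $Q\ge2$ then $X=U$.

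Throughout, $h$ and $\wt h$ are GFF-like fields on $U$ and $\wt U$, with parameters $\xi,\wt\xi>0$. A tilde marks the objects attached to $\wt h$. \emph{The joint law of the two fields is arbitrary unless we say otherwise.} A \emph{coordinate change} is a conformal or anticonformal bijection $\phi$ from a subdomain of $U$ to a subdomain of $\wt U$ such that
\[ h=\wt h\circ\phi+Q\log|\phi'|, \]
where $|\phi'|$ is the norm of the derivative.

\begin{theorem}\label{thm:iso}
Suppose that $\xi=\wt\xi>0$. Almost surely, the isometries from $(X,D)$ onto $(\wt X,\wt D)$ are exactly the restrictions to $X$ of the coordinate changes $U_0\to\wt U_0$ between domains with $X\subseteq U_0\subseteq U$ and $\wt X\subseteq\wt U_0\subseteq\wt U$. If $U$ and $\wt U$ are finitely connected, one can take $U\setminus U_0$ and $\wt U\setminus\wt U_0$ to be finite.
\end{theorem}

For $Q\ge2$ we simply have $U_0=U$ and $\wt U_0=\wt U$. For $Q<2$ the smaller domains appear because $(X,D)$ does not change when a singular point is deleted.

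Taking $\wt h$ to be a resampling of $h$ given its metric space, we see that this space determines the surface, with no measure or marked point needed. Theorems~\ref{thm:MS} and~\ref{thm:GS} therefore extend to every phase. Taking $\phi$ to be deterministic gives the conformal covariance expected in \cite{DG}.

The conformal structure survives much more distortion than this. For a domain $V\subseteq U$, give $V\cap X$ either the restriction of $D$ or the internal metric of $V$. The following results hold for both choices.

\begin{theorem}\label{thm:lip}
The following holds a.s., simultaneously for all domains $V\subseteq U$, $\wt V\subseteq\wt U$ and all $L\ge1$. If $\phi\colon V\cap X\to\wt V\cap\wt X$ is an $L$-bi-Lipschitz bijection, then $\xi=\wt\xi$, the map $\phi$ extends conformally or anticonformally to a domain $V_0$ with $V\cap X\subseteq V_0\subseteq V$, and
\begin{equation}\label{eq:sharp}
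\big\|h-\wt h\circ\phi-Q\log|\phi'|\big\|_{L^\infty(V_0)}\le\xi^{-1}\log L .
\end{equation}
\end{theorem}

Equality holds in \eqref{eq:sharp} when $\wt h=h+\xi^{-1}\log L$ and $\phi$ is the identity. Since $V$ may be random, the theorem also applies to spheres, disks, cones and wedges with their marked points and boundaries included: one deletes these and their preimages, and then removes finitely many isolated singularities.

\begin{theorem}\label{thm:qs}
The following holds a.s., simultaneously for all domains $V\subseteq U$, $\wt V\subseteq\wt U$ and all quasisymmetric bijections $\phi\colon V\cap X\to\wt V\cap\wt X$.
\begin{enumerate}
\item[(a)] We have $Q=\wt Q$, and $\phi$ extends to a locally quasiconformal homeomorphism (possibly reversing orientation) on a domain containing $V\cap X$.
\item[(b)] If $h$ and $\wt h$ are independent, there is no such $\phi$.
\item[(c)] If $\wt h=h$, then $\phi$ is the identity.
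\end{enumerate}
\end{theorem}

For $\gamma\in(0,2]$ no uniformity is needed at all.

\begin{corollary}\label{cor:qc}
Suppose that $Q,\wt Q\ge2$. Then (b), (c) and the equality $Q=\wt Q$ hold a.s.\ for all homeomorphisms $\phi\colon V\to\wt V$ such that
\[ \limsup_{t\to0}\frac{\sup\{\wt D(\phi x,\phi y):D(x,y)\le t\}}{\inf\{\wt D(\phi x,\phi y):D(x,y)\ge t\}}<\infty\qquad\text{for every }x\in V. \]
\end{corollary}

Theorem~\ref{thm:lip} and Corollary~\ref{cor:qc} go beyond Theorems~\ref{thm:MS}--\ref{thm:MT} already for the Brownian map. We do not decide whether the map in Theorem~\ref{thm:qs}(a) must be conformal or anticonformal in every coupling.

\subsection{Proof strategy}

As in \cite{MT}, we first prove that a quasisymmetry is quasiconformal in the Euclidean sense, and then examine it at a point of differentiability.

For the first step we cannot use covers by metric balls. We instead put a short loop around each dyadic disk, which gives a connected network in every phase. A length count on this network bounds the number of continua of a given Euclidean size, no two of which have comparable LQG size and position (Lemma~\ref{lem:pack}). The latter condition is preserved by quasisymmetries. Averaging over scales then yields a Sobolev estimate for $\phi$. This is related to the description of function spaces by hyperbolic fillings \cite{BP,BS} and to the covering arguments of \cite{HK}.

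At almost every $z$, the small scales around $z$ and $\phi(z)$ sample the laws of the two fields. So an inequality which holds at all small scales implies an inequality between probabilities. For a bi-Lipschitz map, the resulting comparison of Gaussian tails forces the derivative to be a similarity. For a quasisymmetry, comparing the probabilities of long thin necks gives $Q=\wt Q$.

To show that coordinate changes are isometries, we follow the plan of \cite{GMcov}: we compare the metrics on good annuli, obtain a Lipschitz bound, and then improve its constant. Here we approximate distances by continuous functions of the field, which lets us treat random maps, and we improve the constant by differentiating along paths.

\subsection{Outline}

Section~\ref{sec:prelim} collects the inputs and reduces to whole-plane fields. We prove Theorem~\ref{thm:lip} in Section~\ref{sec:det}, Theorem~\ref{thm:iso} in Section~\ref{sec:cov}, and the remaining results in Section~\ref{sec:rigid}. Appendix~\ref{app} recovers the Euclidean topology, and is needed only when $Q<2$ or $\wt Q<2$.

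\section{Preliminaries}\label{sec:prelim}

We write $B(z,r)$ for a Euclidean disk, $\A(z;r,s)$ for an open annulus, $|E|$ for area, and $\diam$, $\diam_D$ for the Euclidean and LQG diameters. Until Section~\ref{sec:reduce}, $h$ is a whole-plane GFF with covariance kernel $-\log|x-y|$ on mean-zero test functions. Its circle averages $h_r(z)$ are normalized by $h_1(0)=0$.

\subsection{The LQG metric}

Fix the multiplicative constant in the metric once for each $\xi$. We use the following facts, from \cite[Definition 1.7, Theorem 1.8, Proposition 1.9]{DG} and \cite[Propositions 1.8, 1.10, 1.12, 1.13]{Pfe}.
\begin{enumerate}
\item[(M1)] A.s., $D$ is a lower semicontinuous length metric which is finite on $X\times X$, and the identity map from $(\C,D)$ to the Euclidean plane is continuous.
\item[(M2)] For each open set $O$, the internal metric $D(\cdot,\cdot;O)$ is a.s.\ determined by $h|_O$.
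\item[(M3)] A.s., adding any continuous function $f$ to $h$ multiplies the length element by $e^{\xi f}$.
\item[(M4)] For a fixed similarity $S$, put $h^S=h\circ S+Q\log|S'|$. Then a.s.\ $D_{h^S}=D_h(S\cdot,S\cdot)$.
\item[(M5)] If $K_1,K_2$ are disjoint nondegenerate continua in a domain $O$, then $D(K_1,K_2;O)$ has finite moments of all positive and negative orders.
\item[(M6)] A.s., each point of $X$ is surrounded by loops whose $D$-length and Euclidean diameter are both arbitrarily small.
\end{enumerate}
Reflections are allowed in (M4) because the approximations which converge to $D_h$ in \cite[Theorem 1.3]{DG} commute with them. For $Q\ge2$, $D$ induces the Euclidean topology \cite{GMuniq,DGcrit}. Properties (M2) and (M3) define lengths for GFF-like fields; see \cite[Remark 1.5]{GMuniq}.

\subsection{Distances across and around annuli}

Let $\alpha(z;r,s)$ be the $D$-distance between the boundary circles of $\A(z;r,s)$. Let $\beta(z;r,s)$ be the infimum of the $D$-lengths of Jordan curves in this annulus which separate those circles. Allowing non-simple loops gives the same infimum, since a separating loop contains a separating Jordan curve. For $R\ge2$, set
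\[ a_R(z,r)=\inf_{|x-z|\le Rr}D\big(x,\partial B(x,r/R)\big),\qquad b(z,r)=\sup_{|x-z|\le r}\beta(x;r,1.1r). \]
By the length property, a compact set $K$ satisfies
\begin{equation}\label{eq:a}
\diam_DK\ge a_R(z,r)\quad\text{if $K$ meets $\ol B(z,Rr)$ and $\diam K\ge2r/R$.}
\end{equation}
Put $u(z,r)=\xi h_r(z)+\xi Q\log r$. An \emph{observable} is a jointly measurable process $F(z,r)$ with $\E F(0,1)^2<\infty$ which, for each $(z,r)$, a.s.\ equals one fixed measurable function of $h(z+r\cdot)-h_r(z)$.

\begin{lemma}\label{lem:mom}
Fix $0<s_1<s_2$ and $R\ge2$. After division by $e^{u(z,r)}$, each of $\alpha(z;s_1r,s_2r)$, $\beta(z;s_1r,s_2r)$, $a_R(z,r)$ and $b(z,r)$ is an observable with finite moments of all positive and negative orders.
\end{lemma}

\begin{proof}
By (M3) and (M4) it suffices to bound moments when $(z,r)=(0,1)$. For $\alpha$ this is (M5). A loop around an annulus can be assembled from crossings of finitely many rectangles, so (M5) bounds $\beta$ from above. Using a fine net of centers, $b$ is at most a maximum of finitely many distances around annuli, and $a_R$ is at least a minimum of finitely many distances across annuli. The remaining bounds follow by applying \eqref{eq:a} to loops.
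\end{proof}

\subsection{Averaging and independence across scales}

\begin{lemma}\label{lem:erg}
For an observable $F$, we have $\operatorname{cov}(F(0,1),F(w,1))\to0$ as $w\to\infty$. Moreover, a.s.\ the averages
\[ \frac1n\sum_{k=1}^nF(z,2^{-k})\qquad\text{and}\qquad\frac1T\int_0^TF(z,e^{-t})\,dt \]
converge to $\E F(0,1)$, both for almost every $z$ and in $L^1_{\rm loc}(dz)$.
\end{lemma}

\begin{proof}
For mean-zero test functions $\psi_1,\psi_2$, the covariance of $(h,\psi_1)$ and $(h(w+r\cdot),\psi_2)$ tends to zero when $r=1$ and $w\to\infty$, and also when $w=0$ and $r\to0$. Since the field is Gaussian, translations and dilations are therefore mixing for $h$ modulo constants. This gives the first claim. Convergence for almost every $z$ follows from the theorems of Birkhoff and Fubini. By the $L^2$ maximal ergodic inequality, the supremum of the averages of $|F|$ has finite mean, independent of $z$. It is thus a.s.\ locally integrable, and dominated convergence applies.
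\end{proof}

The next statement is a special case of \cite[Lemma 3.1]{GMloc}.

\begin{lemma}\label{lem:ann}
There are constants $p<1$ and $c<\infty$ with the following property. Fix $x\in\C$, $r>0$ and $n\in\N$. For $n<k\le2n$, let $E_k$ be an event of probability at least $p$ determined by the restriction of $h$ to $\A(x;20^{-k}r,10\cdot20^{-k}r)$, modulo constants. Then with probability at least $1-c\,20^{-20n}$, at least $2n/3$ of these events occur.
\end{lemma}

We will use it with the grids $\mathcal G_n=20^{-3n}\Z^2\cap B(0,n)$. The failure probability remains summable in $n$ after a union bound over $\mathcal G_n^3$.

\subsection{A network of loops}\label{sec:net}

A \emph{vertex} $v$ consists of a level $k_v\in\{0,1,\dots\}$ and a point $z_v\in r_v\Z^2$, where $r_v=2^{-k_v}$. The disks $B_v=B(z_v,r_v)$ of each level cover the plane. Choose a Jordan curve $J_v$ around $\A(z_v;r_v,1.1r_v)$ with $D$-length $\ell_v\le2\beta(z_v;r_v,1.1r_v)$. Set
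\[ a_v=a_2(z_v,r_v),\qquad\theta_v=\ell_v/a_v\ge1. \]
If $k_v\ge1$, choose a \emph{parent} of level $k_v-1$ whose center is at distance $\sqrt2r_v$, $2r_v$ or $\sqrt5r_v$ from $z_v$. One exists for each parity class of $z_v/r_v$. The curve $J_v$ has points both inside and outside the loop of its parent, so the two loops intersect. For the same reason, the loops of nearest neighbors of one level intersect.

For compact $E$, let $\mathcal V_n(E)=\{v:k_v\le n,\ \dist(z_v,E)\le3r_v\}$. This set is closed under taking parents.

\begin{lemma}\label{lem:net}
There is a constant $C=C(\xi)$ such that a.s., for every compact $E$,
\[ \limsup_{n\to\infty}\frac1n\sum_{v\in\mathcal V_n(E)}r_v^2\theta_v^5\le C|E|\qquad\text{and}\qquad\diam_D\bigcup_{v\in\mathcal V_n(E)}J_v\le2^{O(n)}. \]
\end{lemma}

\begin{proof}
For $z\in B_v$ we have $\theta_v\le2b(z,r_v)/a_3(z,r_v)$. So $r_v^2\theta_v^5\le C\int_{B_v}F(z,r_v)\,dz$ for the observable $F=(b/a_3)^5$. The disks of one level have bounded overlap, and for large levels they lie in any given neighborhood of $E$. Lemma~\ref{lem:erg} gives the first bound.

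For the second we may take $E=\ol B(0,R)$ with $R\in\N$. Following parents joins each loop to one of finitely many loops of level zero. By Lemma~\ref{lem:mom} and the Cauchy--Schwarz inequality, $\E\sum_{v\in\mathcal V_n(E)}\ell_v\le2^{O(n)}$. Markov's inequality and the Borel--Cantelli lemma finish the proof.
\end{proof}

\subsection{Reduction to whole-plane fields}\label{sec:reduce}

Let $h$ be GFF-like and exhaust $U$ by deterministic domains $W\Subset U$. After enlarging the probability space, we can write $h=h^\circ+f$ on each $W$. Here $f$ is continuous and the law of $h^\circ$ is absolutely continuous with respect to that of a whole-plane GFF.

For any domain $V\subseteq U$ and any $z\in V\cap W$, the metrics $D_h$, $D_h(\cdot,\cdot;V)$ and $D_{h^\circ}$ are bi-Lipschitz equivalent on a Euclidean neighborhood of $z$. To see this, take $\ol B(z,3r)\subseteq V\cap W$ and a rectifiable curve $J$ around $\A(z;r,2r)$. A path between points of $B(z,r)$ which leaves $B(z,3r)$ has length at least $\alpha(z;2r,3r)>0$. Rerouting it along $J$ thus multiplies its length by a bounded factor. Inside $B(z,3r)$, lengths are comparable by (M3).

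For two whole-plane fields, call a Euclidean homeomorphism $\phi\colon V\to\wt V$ between domains \emph{admissible} if it restricts to a quasisymmetric bijection $(V\cap X,D)\to(\wt V\cap\wt X,\wt D)$. By Lemma~\ref{lem:top} and the last paragraph, every map in Theorems~\ref{thm:lip} and~\ref{thm:qs} extends to a homeomorphism on a domain $V_0\supseteq V\cap X$, and near each point of $V_0$ this extension is admissible for $h^\circ$ and $\wt h^\circ$. A bi-Lipschitz map remains locally bi-Lipschitz.

\emph{In the lemmas and propositions of Sections~\ref{sec:det}--\ref{sec:rigid}, $h$ and $\wt h$ are whole-plane GFFs, and each assertion holds a.s.\ for all maps at once.} Except in Proposition~\ref{prop:ind}, the exceptional event is the union of a null event for $h$ and a null event for $\wt h$. These assertions therefore apply to $h^\circ$ and $\wt h^\circ$ in any coupling.

The set $V\cap X$ is $D$-connected (Appendix~\ref{app}). So for an admissible map and its inverse, $\eta$ can be taken of the form $C\max(t^s,t^{1/s})$ \cite[Corollary 11.5]{Hei}. Consequently there is $\kappa\in\N$ such that, with $\omega(t)=\kappa(1+t)^\kappa$,
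\begin{equation}\label{eq:qs}
\frac{\diam_DK_1}{\diam_DK_2}\le\omega\left(\frac{\diam_{\wt D}\phi(K_1)}{\diam_{\wt D}\phi(K_2)}\right)
\end{equation}
for all intersecting $K_1,K_2\subseteq V\cap X$ of finite positive $D$-diameter, and likewise for $\phi^{-1}$. Indeed, apply the definition for $\phi^{-1}$ to the images of $x\in K_1\cap K_2$, of any $y\in K_1$, and of a point $w\in K_2$ with $\wt D(\phi x,\phi w)\ge\frac13\diam_{\wt D}\phi(K_2)$.

\section{LQG metrics determine their embedding}\label{sec:det}

We prove quasiconformality in Section~\ref{sec:count}, compare the two surfaces near a typical point in Section~\ref{sec:typ}, and identify the map and the field in Section~\ref{sec:bilip}.

\subsection{The counting argument}\label{sec:count}

Call two sets \emph{close} if $\diam_D(K_1\cup K_2)\le10\min(\diam_DK_1,\diam_DK_2)$.

\begin{lemma}\label{lem:pack}
For each compact $E$ there is a finite random $C_E$ with the following property. Let $m,N\in\N$, and let $\mathcal K$ be a finite family of continua in $E\cap X$, no two of which are close. Suppose that $\diam K\ge3\cdot2^{-m}$ and $\diam_DK\le2^N$ for all $K\in\mathcal K$. Then
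\[ \#\mathcal K\le8\sum_{v\in\mathcal V_m(E)}\theta_v+C_EN. \]
\end{lemma}

\begin{proof}
Fix $t\in2^\Z$ and consider those $K$ with $t\le\diam_DK<2t$. Their open $t$-neighborhoods $K^t$ for $D$ are pairwise disjoint and have $D$-diameter at most $4t$. Each such $K$ meets a loop $J_{v_0}$ of level $m$. Let $v_1,\dots,v_m\in\mathcal V_m(E)$ be the successive ancestors of $v_0$.

Suppose first that $K^t$ contains all the $J_{v_i}$. Then $4t\ge a_{v_m}$, and $v_m$ is one of finitely many vertices of level zero. So there are $O(N)$ possible values of $t$. By disjointness, each pair $(t,v_m)$ arises from at most one $K$. This accounts for the term $C_EN$.

Otherwise, let $j$ be the first index with $J_{v_j}\not\subseteq K^t$. The set $J_{v_0}\cup\dots\cup J_{v_j}$ is $D$-connected, meets $K$, and leaves $K^t$. Its intersection with $K^t$ therefore has one-dimensional Hausdorff measure at least $t$ for $D$. Also $a_{v_i}\le4t$ for every $i\le j$. This follows from \eqref{eq:a}, applied to $K$ if $i=0$ and to $J_{v_{i-1}}\subseteq K^t$ if $i\ge1$. By disjointness, the number of these $K$ is at most
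\[ t^{-1}\sum_{v\in\mathcal V_m(E)}\ell_v\mathbf 1_{\{a_v\le4t\}}. \]
The sum of $t^{-1}$ over dyadic $t\ge a_v/4$ is at most $8/a_v$, which gives the claim.
\end{proof}

\begin{proposition}\label{prop:qc}
If $\phi$ is admissible, then $\phi$ or $\ol\phi$ is quasiconformal.
\end{proposition}

\begin{proof}
Constants $C$ depend only on $\kappa,\xi,\wt\xi$. Fix a compact $E\subseteq V$, and let $\mathcal W_n$ be the set of vertices with $n<k_v\le2n$ and $\ol B(z_v,2r_v)\subseteq E$. The first two steps show that
\begin{equation}\label{eq:energy}
\sum_{v\in\mathcal W_n}r_v\diam\phi(J_v)\le Cn\sqrt{|E|\,|\phi(E)|}+o(n).
\end{equation}

\emph{Step 1: grouping arcs.} For $v\in\mathcal W_n$, cut $J_v$ into $N_v=\lceil2\omega(10)\theta_v\rceil$ arcs of equal $D$-length. Go through all the arcs $P$ in decreasing order of $\diam\phi(P)$. Select an arc if its image is not close, for $\wt D$, to the image of an arc already selected. In this way each arc $P$ is assigned to a selected arc $P^*$, possibly itself, such that the images are close and $\diam\phi(P)\le\diam\phi(P^*)$.

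Write $v\sim P^*$ if some arc $P$ of $J_v$ is assigned to $P^*$. In this case \eqref{eq:qs} gives
\[ \diam_D(P\cup P^*)\le\omega(10)\diam_DP\le a_v/2, \]
and so $P^*\subseteq B(z_v,2r_v)$. Hence at most $25$ vertices of each level satisfy $v\sim P^*$. Put
\[ w(P^*)=\sum_{v\sim P^*}N_vr_v,\qquad\mu=\max_{v\sim P^*}N_v^2r_v. \]
Every $v\sim P^*$ has $r_v\le\mu$ and $N_vr_v\le\sqrt{\mu r_v}$. Summing a geometric series gives $w(P^*)\le C\mu$. Each $v$ is related to at most $N_v$ selected arcs, so Lemma~\ref{lem:net} yields
\begin{equation}\label{eq:w}
\sum_{P^*}w(P^*)^2\le C\sum_{v\in\mathcal W_n}N_v^5r_v^2\le Cn|E|+o(n).
\end{equation}

\emph{Step 2: counting images.} The sets $\phi(P^*)$ have $\wt D$-diameter at most $2^{O(n)}$. This follows from Lemma~\ref{lem:net} and the inverse form of \eqref{eq:qs}, by comparing a fixed two-point set with its union with all the loops. By uniform continuity, their Euclidean diameters are less than $6\cdot2^{-m_n}$ for some $m_n\to\infty$.

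For $m_n\le m\le3n$, apply Lemma~\ref{lem:pack} for $\wt h$ to the selected images with diameter in $[3\cdot2^{-m},6\cdot2^{-m})$. There are $O(n4^{2n})$ arcs in all by \eqref{eq:w}, so the images of diameter below $3\cdot2^{-3n}$ contribute $o(1)$ to the next sum. We obtain
\begin{align*}
\sum_{P^*}(\diam\phi(P^*))^2
&\le C\sum_{m=m_n}^{3n}4^{-m}\bigg(\sum_{v\in\mathcal V_m(\phi(E))}\wt\theta_v+O(n)\bigg)+o(1)\\
&\le C\sum_{v\in\mathcal V_{3n}(\phi(E))}r_v^2\wt\theta_v+o(n)\le Cn|\phi(E)|+o(n).
\end{align*}
The left side of \eqref{eq:energy} is at most $\sum_{P^*}w(P^*)\diam\phi(P^*)$. So \eqref{eq:energy} follows from the Cauchy--Schwarz inequality.

\emph{Step 3: the Sobolev estimate.} For each level $k$, take a smooth partition of unity $(\chi_v)$ subordinate to the disks $B_v$, with $|\nabla\chi_v|\le C/r_v$. The functions $\phi_k=\sum_v\chi_v\phi(z_v)$ converge locally uniformly to $\phi$, and
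\[ \nabla\phi_k(z)=\sum_v(\phi(z_v)-\phi(z))\nabla\chi_v(z). \]
The curve $\phi(J_v)$ surrounds $\phi(B_v)$. So for open $O\Subset\operatorname{int}E$ and large $n$, the sum $\sum_{k=n+1}^{2n}\int_O|\nabla\phi_k|$ is at most $C$ times the left side of \eqref{eq:energy}. Choose the best $k$ and let $n\to\infty$. This shows that the distributional derivative of $\phi$ is a measure with
$|\nabla\phi|(\operatorname{int}E)\le C\sqrt{|E|\,|\phi(E)|}$.
Applying this to shrinking closed neighborhoods gives
\[ |\nabla\phi|(E)\le C\sqrt{|E|\,|\phi(E)|}\qquad\text{for every compact }E\subseteq V. \]
Thus $|\nabla\phi|$ is absolutely continuous. Differentiating on small disks gives $|\nabla\phi|^2\le C\nu$ almost everywhere, where $\nu\in L^1_{\rm loc}$ is the density of the absolutely continuous part of $E\mapsto|\phi(E)|$. So $\phi\in W^{1,2}_{\rm loc}$. By the Gehring--Lehto theorem $\phi$ is differentiable almost everywhere, and hence $\nu=|\det\nabla\phi|$ almost everywhere. This is the analytic definition of quasiconformality \cite[Chapters 2 and 3]{AIM}.
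\end{proof}

\subsection{Comparison at a typical point}\label{sec:typ}

A quasiconformal map has an invertible derivative almost everywhere, and it and its inverse preserve null sets \cite[Chapter 3]{AIM}. So for admissible $\phi$, almost every $z\in V$ is \emph{regular} in the following sense: $\phi$ has an invertible derivative $A$ at $z$, and the pointwise limits of Lemma~\ref{lem:erg} hold at $z$ for $h$ and at $\wt z=\phi(z)$ for $\wt h$. We require this only for the observables used below. Their parameters range over deterministic countable sets.

Suppose that two events at scale $r$, one for $h$ at $z$ and one for $\wt h$ at $\wt z$, have indicators among these observables. Comparing their frequencies along $r=2^{-k}$ gives the following principle.
\begin{quote}
(T) If one of the events implies the other for all small $r$, then its probability at $(0,1)$ is at most the probability of the other at $(0,1)$.
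\end{quote}

Fix a regular point and an integer $M\ge8\max(\|A\|,\|A^{-1}\|)$. We say that $(x,\wt x,\rho)$ is \emph{aligned} if
\[ \ol B(x,M\rho)\subseteq V,\qquad\phi(\ol B(x,\rho/M))\subseteq B(\wt x,\rho),\qquad\phi(\ol B(x,2\rho))\subseteq B(\wt x,M\rho), \]
and the same holds for $\phi^{-1}$ with the two sides exchanged. By the differentiability of $\phi$ at $z$ and of $\phi^{-1}$ at $\wt z$, for each fixed $C$ and all small $\rho$,
\begin{equation}\label{eq:align}
(x,\wt x,\rho)\text{ is aligned if }\ |x-z|\le C\rho\ \text{ and }\ |\wt x-\wt z-A(x-z)|\le\rho/M.
\end{equation}

\subsection{Identifying the map and the field}\label{sec:bilip}

\begin{proposition}\label{prop:conf}
If an admissible map $\phi$ is bi-Lipschitz from $D$ to $\wt D$, then $\xi=\wt\xi$ and $\phi$ is conformal or anticonformal.
\end{proposition}

\begin{proof}
Let $L$ be the bi-Lipschitz constant and let $z$ be regular. If $(x,\wt x,\rho)$ is aligned, then the preimage of a path across $\A(\wt x;\rho/M,M\rho)$ crosses $\A(x;\rho,2\rho)$. So $\alpha(x;\rho,2\rho)\le L\wt\alpha(\wt x;\rho/M,M\rho)$, and symmetrically. It follows that
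\begin{equation}\label{eq:u}
|u(x,\rho)-\wt u(\wt x,\rho)|\le\log L+Z(x,\rho)+\wt Z(\wt x,\rho),
\end{equation}
where $Z$ is the observable
\[ Z(x,\rho)=|\log\alpha(x;\rho,2\rho)-u(x,\rho)|+|\log\alpha(x;\rho/M,M\rho)-u(x,\rho)|. \]

Take $\psi\ne0$ from a countable dense set of mean-zero test functions. For small rational $\ep>0$, choose a rational matrix $A_\ep$ with $\|A_\ep-A\|\le\ep^2$. Define the observables
\[ G(x,r)=\int\psi(w)u(x+rw,\ep r)\,dw,\qquad H(x,r)=\int|\psi(w)|Z(x+rw,\ep r)\,dw. \]
Define $\wt G,\wt H$ from $\wt h$ in the same way, with $x+rA_\ep w$ in place of $x+rw$. By \eqref{eq:align}, the triples $(z+rw,\wt z+rA_\ep w,\ep r)$ with $w\in\operatorname{supp}\psi$ are aligned for all small $r$. Integrate \eqref{eq:u} against $|\psi|$ and apply (T). For a fixed integer $C_1\ge\|\psi\|_1\log L$ and all $t\in\Z$, we get
\begin{equation}\label{eq:tails}
\p[(G-H)(0,1)>t+C_1]\le\p[(\wt G+\wt H)(0,1)>t].
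\end{equation}

Now let $\ep\to0$. By scaling and the covariance statement of Lemma~\ref{lem:erg}, the variances of $H(0,1)$ and $\wt H(0,1)$ tend to zero. Their means do not depend on $\ep$. The variables $G(0,1)$ and $\wt G(0,1)$ are centered Gaussians whose variances converge to
\[ \sigma^2=-\xi^2\iint\psi(x)\psi(y)\log|x-y|\,dx\,dy,\qquad\wt\sigma^2=-\wt\xi^2\iint\psi(x)\psi(y)\log|A(x-y)|\,dx\,dy. \]
So in the limit \eqref{eq:tails} compares two Gaussian tails, up to a shift which does not depend on $t$. Letting $t\to\infty$ gives $\sigma\le\wt\sigma$. The other sign in \eqref{eq:u} gives $\wt\sigma\le\sigma$.

By density and polarization, the even function $k(w)=\xi^2\log|w|-\wt\xi^2\log|Aw|$ satisfies $\iint\psi_1(x)\psi_2(y)k(x-y)\,dx\,dy=0$ for all mean-zero $\psi_1,\psi_2$. Taking these to be partial derivatives of test functions shows that the second distributional derivatives of $k$ vanish. Hence $k$ is affine and even, so it is constant. Therefore $\xi=\wt\xi$ and $A$ is a similarity. This holds at almost every $z$, and a quasiconformal map whose derivative is almost everywhere a similarity is conformal. We apply this to $\phi$ or $\ol\phi$.
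\end{proof}

\begin{proposition}\label{prop:field}
Let $\xi=\wt\xi$, let $L>0$, and let $\phi\colon V\to\wt V$ be conformal or anticonformal. Suppose that $\len(\phi^{-1}\circ P;D)\le L\len(P;\wt D)$ for all $\wt D$-rectifiable paths $P$ in $\wt V$. Then, as distributions on $V$,
\[ h-\wt h\circ\phi-Q\log|\phi'|\le\xi^{-1}\log L. \]
\end{proposition}

\begin{proof}
For $\lambda>1$, consider the observable $Y_\lambda(z,r)=\log\alpha(z;r,\lambda r)-u(z,r)$. Its mean $m(\lambda)$ is nondecreasing. Fix a continuity point $\lambda$ of $m$. For rational $\delta>0$, put $\lambda_\delta=e^{2\delta}\lambda$ and $s=s(z)=\log|\phi'(z)|-\delta$.

For large $t$, uniformly for $z$ in a compact set, the preimage of a path across $\A(\phi(z);e^{s-t},\lambda_\delta e^{s-t})$ crosses $\A(z;e^{-t},\lambda e^{-t})$. Taking logarithms of the distances across gives
\[ \xi h_{e^{-t}}(z)+Y_\lambda(z,e^{-t})\le\log L+\xi Qs+\xi\wt h_{e^{s-t}}(\phi(z))+\wt Y_{\lambda_\delta}(\phi(z),e^{s-t}). \]
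Average over $t\in[T,2T]$, where $T\in\N$. Let $C$ be an integer bound for $|s|$. Replacing the radius $e^{s-t}$ by $e^{-t}$ changes the average of the right side by at most $\Delta_T(\phi(z))$, where
\[ \Delta_T(x)=\frac1T\int_{\{|t-T|\le C\}\cup\{|t-2T|\le C\}}\big(\xi|\wt h_{e^{-t}}(x)|+|\wt Y_{\lambda_\delta}(x,e^{-t})|\big)\,dt. \]
Since $\wt h_{e^{-t}}(x)$ has variance $t+O(1)$, the integral of $\Delta_T$ over a fixed disk has fourth moment $O(T^{-2})$. So a.s.\ $\Delta_T\to0$ in $L^1_{\rm loc}$.

Circle averages converge to the field as distributions, and Lemma~\ref{lem:erg} applies to the $Y$ terms. Letting $T\to\infty$ therefore gives
\[ \xi h+m(\lambda)\le\log L+\xi Q(\log|\phi'|-\delta)+\xi\wt h\circ\phi+m(\lambda_\delta). \]
Now let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
By Section~\ref{sec:reduce} and Proposition~\ref{prop:conf}, we have $\xi=\wt\xi$, and the extension of $\phi$ to $V_0$ is conformal or anticonformal. Write $h=h^\circ+f$ and $\wt h=\wt h^\circ+\wt f$ near a given point. On a small enough disk, $f-\wt f\circ\phi$ is within $\ep$ of a constant $c$. By (M3), Proposition~\ref{prop:field} applies there to $h^\circ,\wt h^\circ$ with constant $Le^{\xi(\ep-c)}$. On this disk we get
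\[ h-\wt h\circ\phi-Q\log|\phi'|\le\xi^{-1}\log L+2\ep. \]
A partition of unity extends this to $V_0$, and $\ep$ is arbitrary. The same argument for $\phi^{-1}$ gives the lower bound $-\xi^{-1}\log L$. A distribution lying between two constants is a bounded function, so \eqref{eq:sharp} follows.
\end{proof}

\section{Coordinate changes are isometries}\label{sec:cov}

We use Kirchheim's differentiation theorem \cite[Theorem 2]{Kir}. For a Lipschitz path $P$ in a metric space $(Y,d)$ and almost every $t$, there is a number $\sigma(t)$, the \emph{speed}, such that
\begin{equation}\label{eq:speed}
d(P(s_0),P(s_1))=\sigma(t)|s_1-s_0|+o(|s_0-t|+|s_1-t|).
\end{equation}
The length of $P$ is the integral of its speed.

\begin{proposition}\label{prop:cov}
Let $\xi=\wt\xi$, and let $\phi\colon V\to\wt V$ be conformal or anticonformal. Suppose that $\wt h\circ\phi+Q\log|\phi'|=h+g$ with $g$ continuous. If $P$ is a path in $V$ parameterized by $D$-length, then $\phi\circ P$ is Lipschitz for $\wt D$, with speed at most $e^{\xi g(P(t))}$ for almost every $t$.
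\end{proposition}

\begin{proof}
\emph{Step 1: a good event.} Fix a rational $\delta>0$, and let $O=\A(0;1,10)$. We refer to $\A(0;2,3)$ and $\A(0;6,7)$ as the inner and outer annulus. Consider disks $\ol B(w,\rho)$ with rational center in one of these annuli and rational radius $\rho<1/8$. Call such a disk \emph{short} if $\beta(w;2\rho,1/4)\le\delta\alpha(0;4,5)$.

By (M6) and compactness, a rectifiable Jordan curve around either annulus is covered by finitely many short disks centered in that annulus. So for a large deterministic finite family $\mathcal B$ of disks, the following has probability as close to one as we like.
\begin{enumerate}
\item[(G1)] Every path across either annulus meets a short disk of $\mathcal B$ centered in that annulus.
\end{enumerate}

List the following quantities: $\beta(0;8,9)$; the numbers $\beta(w;2\rho,1/4)$ for $\ol B(w,\rho)\in\mathcal B$; and the distances $D(B_0,B_1;O)$ for $B_0,B_1\in\mathcal B$ centered in the inner and outer annulus respectively. Fix $\psi_0\in C_c^\infty(O)$ with integral one. For each listed quantity $F$, the variable $\log F-\xi(h,\psi_0)$ is finite and is determined by $h|_O$ modulo constants. It can thus be approximated in probability by Lipschitz functions of finitely many pairings. Hence there are mean-zero $\psi_1,\dots,\psi_m\in C_c^\infty(O)$, Lipschitz functions $G_F$, and an integer $N$, such that the following also have probability as close to one as we like.
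\begin{enumerate}
\item[(G2)] For each listed $F$, we have $|\log F-\xi(h,\psi_0)-G_F((h,\psi_1),\dots,(h,\psi_m))|\le\delta$.
\item[(G3)] We have $|(h,\psi)|\le N\|\psi\|_{C^N}$ for all mean-zero $\psi$ supported in a fixed compact subset of $O$ whose interior contains the supports of the $\psi_i$.
\item[(G4)] We have $\beta(0;8,9)\le N\alpha(0;4,5)$.
\end{enumerate}
We arrange that (G1)--(G4) hold together with probability at least the constant $p$ of Lemma~\ref{lem:ann}. This event is determined by $h|_O$ modulo constants. Call a similarity $S$ \emph{good} for $h$ if the event holds for $h^S$.

\emph{Step 2: common good scales.} Apply Lemma~\ref{lem:ann} to each field separately. A.s., for all large $n$ and all $x,\zeta\in\mathcal G_n$ with $\zeta\ne0$, the map $y\mapsto x+20^{-k}\zeta y$ is good for at least $2n/3$ values of $k\in(n,2n]$. The same holds with $\ol y$ in place of $y$.

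Fix any $z\in V$, and approximate $z$, $\phi(z)$ and the derivative of $\phi$ at $z$ by points of $\mathcal G_n$. Two sets of $2n/3$ values of $k$ must intersect. We thus find a sequence of similarities $S(y)=x+ry$ and $\wt S$, good for $h$ and $\wt h$ respectively, such that $r\to0$, $|x-z|=o(r)$, and
\[ \phi_r:=\wt S^{-1}\circ\phi\circ S\to\mathrm{id} \]
locally uniformly with all derivatives.

We have $\wt h^{\wt S}\circ\phi_r+Q\log|\phi_r'|=h^S+g\circ S$. The functions $|\phi_r'|^2\psi_i\circ\phi_r-\psi_i$ have mean zero and tend to zero in $C^N$. So (G3) gives
\[ (\wt h^{\wt S},\psi_i)=(h^S,\psi_i)+g(z)\int\psi_i+o(1),\qquad0\le i\le m. \]
By (G2), for small $r$ each listed quantity for $\wt D(\wt S\cdot,\wt S\cdot)$ is at most $\lambda:=e^{\xi g(z)+3\delta}$ times the same quantity for $D(S\cdot,S\cdot)$. Below we write $\alpha_r=\alpha(x;4r,5r)$.

\emph{Step 3: the Lipschitz bound.} Fix times $t_0<t_1$. For each $t\in[t_0,t_1]$, apply Step 2 at $z=P(t)$ with $r$ small. By (G4), there is a Jordan curve $J^t$ of arbitrarily small diameter which surrounds $\ol B(x,5r)$ and whose image has $\wt D$-length at most $2\lambda N\alpha_r$. Let $I_t$ be the largest relatively open interval of $[t_0,t_1]$ around $t$ during which $P$ is inside $J^t$. As $P$ is not constant on $[t_0,t_1]$, this interval has length at least $\alpha_r$ when $r$ is small.

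Take a minimal finite subcover of the intervals $I_t$. It has overlap at most two. So the corresponding curves $\phi(J^t)$ have total $\wt D$-length at most $C(t_1-t_0)$, where $C$ depends only on $N$, $\delta$ and the maximum of $g$ on $P$. Discard each curve whose inside is contained in the inside of another remaining curve. Two Jordan domains which meet and are not nested have intersecting boundaries, so the remaining curves have connected union. This union passes arbitrarily near $P(t_0)$ and $P(t_1)$. By lower semicontinuity, $\wt D(\phi(P(t_0)),\phi(P(t_1)))\le C(t_1-t_0)$.

\emph{Step 4: the speed.} Let $t$ be an interior time at which \eqref{eq:speed} holds for $P$ with speed $1$ and for $\phi\circ P$ with speed $\sigma$. Apply Step 2 at $z=P(t)$. By (G4), choose a Jordan curve around $\A(x;8r,9r)$ of $D$-length at most $2N\alpha_r$. Let $t_-<t<t_+$ be the nearest times at which $P$ hits it. Then $t_\pm\to t$ as $r\to0$, and \eqref{eq:speed} for $P$ gives $t_+-t_-\le3N\alpha_r$ for small $r$.

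Consider $P$ from its last visit to $\ol B(x,3r/2)$ before $t_+$ until $t_+$. By (G1), there are times $\tau_0<\tau_1$ in this period, and short disks $B_0,B_1$ centered in the inner and outer annulus, with $P(\tau_i)\in S(B_i)$. Hence
\[ \alpha_r\le D(S(B_0),S(B_1);S(O))\le\tau_1-\tau_0. \]
Write $B_i=\ol B(w_i,\rho_i)$. By Step 2, there is a Jordan curve $\wt J_i$ around $\wt S(\A(w_i;2\rho_i,1/4))$ of $\wt D$-length at most $2\lambda\delta\alpha_r$. Since $\phi_r\to\mathrm{id}$ and $\mathcal B$ is finite, for small $r$ this curve surrounds $\phi(P(\tau_i))$, and surrounds neither $\phi(P(t))$ nor $\phi(P(t_+))$. So there are $s_0\in(t,\tau_0)$ and $s_1\in(\tau_1,t_+)$ with $\phi(P(s_i))\in\wt J_i$.

Every path from $\wt S(B_0)$ to $\wt S(B_1)$ meets both curves. Step 2 therefore gives
\[ \wt D(\phi(P(s_0)),\phi(P(s_1)))\le\lambda(\tau_1-\tau_0)+4\lambda\delta\alpha_r\le\lambda(1+4\delta)(s_1-s_0). \]
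As $s_1-t\le3N\alpha_r\le3N(s_1-s_0)$, the left side equals $(\sigma+o(1))(s_1-s_0)$ by \eqref{eq:speed}. Thus $\sigma\le(1+4\delta)e^{\xi g(z)+3\delta}$. Now let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
An isometry extends to a coordinate change by Theorem~\ref{thm:lip} with $L=1$. The finiteness statement is part of Lemma~\ref{lem:top}.

Conversely, let $\phi\colon U_0\to\wt U_0$ be a coordinate change. Apply Proposition~\ref{prop:cov} to $h^\circ$ and $\wt h^\circ$ with $g=f-\wt f\circ\phi$. By (M3), $\phi$ does not increase LQG lengths. The same holds for $\phi^{-1}$. Every nonconstant rectifiable path lies in $X\subseteq U_0$, and every point of $X$ lies on such a path. The same is true for $\wt X$. So $\phi$ maps $X$ isometrically onto $\wt X$.
\end{proof}

\section{Quasisymmetric rigidity}\label{sec:rigid}

\subsection{The central charge}

Fix an admissible $\phi$, a regular point $z$, and $M$ as in Section~\ref{sec:typ}. For $T\in\N$, write $\rho=e^{-T}r$ and define the observables
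\[ R_T(x,r)=\frac{\alpha(x;r,2r)}{\beta(x;\rho,2\rho)},\qquad\wt\Gamma_T(\wt x,r)=\frac{\wt\alpha(\wt x;\rho/M,Mr)}{\wt a_M(\wt x,\rho)}. \]

\begin{lemma}\label{lem:ratio}
If $(x,\wt x,\rho)$ and $(x,\wt x,r)$ are aligned, then $R_T(x,r)\le\omega(\wt\Gamma_T(\wt x,r))$.
\end{lemma}

\begin{proof}
Let $J$ be a rectifiable Jordan curve around $\A(x;\rho,2\rho)$. Its image surrounds $\ol B(\wt x,\rho/M)$ and lies in $B(\wt x,M\rho)$. By \eqref{eq:a}, $\diam_{\wt D}\phi(J)\ge\wt a_M(\wt x,\rho)$. Let $P$ be a $\wt D$-rectifiable path across $\A(\wt x;\rho/M,Mr)$ which stays in its closure. Then $P$ meets $\phi(J)$, and $\phi^{-1}(P)$ crosses $\A(x;r,2r)$. Apply \eqref{eq:qs} with $K_1=\phi^{-1}(P)$ and $K_2=J$, and let the lengths of $P$ and $J$ approach their infima.
\end{proof}

\begin{proposition}\label{prop:Q}
If an admissible map exists, then $Q=\wt Q$.
\end{proposition}

\begin{proof}
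By Lemma~\ref{lem:ratio} at $(z,\wt z)$ and (T), for rational $\ep>0$ and $T\in\N$,
\begin{equation}\label{eq:neck}
\p[\wt\Gamma_T(0,1)\le e^{\ep T}]\le\p[R_T(0,1)\le\omega(e^{\ep T})].
\end{equation}
Fix a small $\ep$ and let $T\to\infty$. Constants $C$ will not depend on $\ep$ or $T$. Call an event negligible if its probability decays faster than every exponential in $T$. By Lemma~\ref{lem:mom}, outside a negligible event each distance used below is within a factor $e^{\ep T/8}$ of $e^u$ or $e^{\wt u}$ at its own scale. Recall that $W_t=h_{e^{-t}}(0)$ is a standard Brownian motion and that $u(0,e^{-t})=\xi(W_t-Qt)$.

Up to a negligible event, the event on the right of \eqref{eq:neck} forces $W_T\ge(Q-C\ep)T$. Its probability is thus at most $\exp(-(Q^2/2-C\ep)T)$ for large $T$.

For the left side, joining crossings and loops gives
\[ \wt\alpha(0;e^{-T}/M,M)\le\sum_s\big(\wt\alpha(0;s,4s)+\wt\beta(0;s,2s)\big), \]
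where $s$ ranges over the $O(T)$ dyadic numbers in $[e^{-T}/(2M),M]$. So, up to a negligible event, the event on the left of \eqref{eq:neck} occurs whenever $\wt\xi|\wt W_t-\wt Qt|\le\ep T/4$ for all $t\in[-\log M,T+\log(2M)]$. By the Cameron--Martin formula, this has probability at least $\exp(-(\wt Q^2/2+C\ep)T)$ for large $T$.

Letting $\ep\to0$ gives $Q\le\wt Q$. The inverse map gives the opposite inequality.
\end{proof}

\subsection{Independent surfaces and self-maps}

The idea of combining differentiability with independence in the next proof comes from \cite{MT}.

\begin{proposition}\label{prop:ind}
If $h$ and $\wt h$ are independent, then a.s.\ there is no admissible map.
\end{proposition}

\begin{proof}
It suffices to rule out maps with given integers $\kappa$ and $M$. Choose $\Theta$ with $\p[\wt\Gamma_1(0,1)\le\Theta]\ge3/4$. We also have $\p[R_1(0,1)>\omega(\Theta)]>0$. Indeed, take a bump function supported in $B(0,1)$ and equal to one on $B(0,2/e)$. Subtracting $c$ times this function from $h$ multiplies $R_1(0,1)$ by $e^{\xi c}$ and preserves null events.

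Let $w_i=2+i/N$ for $1\le i\le N$. By the covariance statement of Lemma~\ref{lem:erg} and Chebyshev's inequality, we can choose $N$ large and then $\ep<1/(3M^2)$ small so that the following hold.
\begin{enumerate}
\item[(i)] For each $\zeta$ with $1/M\le|\zeta|\le M$, with probability at least $p$ at least $N/2$ indices satisfy $\wt\Gamma_1(\zeta w_i,\ep)\le\Theta$.
\item[(ii)] For each fixed set $I$ of at least $N/2$ indices, with probability at least $p$ some $i\in I$ satisfies $R_1(w_i,\ep)>\omega(\Theta)$.
\end{enumerate}
These events are determined by the fields modulo constants in $\A(0;|\zeta|,10|\zeta|)$ and $\A(0;1,10)$ respectively.

Fix $x,\wt x,\zeta\in\mathcal G_n$ with $1/M\le|\zeta|\le M$. Apply Lemma~\ref{lem:ann} to $\wt h$ and the event (i), translated to $\wt x$ and scaled by $r=20^{-k}$. Then condition on $\wt h$ and apply the lemma to $h$ around $x$. At scales where (i) holds, we use the event (ii) with the indices supplied by (i). At the other scales we use the sure event. Outside an event of probability $2c\,20^{-20n}$, both fields succeed at some common $k\in(n,2n]$. For this $k$ and some $i$,
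\begin{equation}\label{eq:bad}
R_1(x+rw_i,\ep r)>\omega\big(\wt\Gamma_1(\wt x+r\zeta w_i,\ep r)\big).
\end{equation}
By the Borel--Cantelli lemma, a.s.\ this holds for all large $n$ and all such $x,\wt x,\zeta$.

Suppose that an admissible map with constant $\kappa$ has derivative $A$ at $z$, with $\|A^{\pm1}\|\le M/8$. Take $x,\wt x,\zeta\in\mathcal G_n$ nearest to $z$, $\phi(z)$ and $A(1)$. Since $w_i$ is real,
\[ |\wt x+r\zeta w_i-\phi(z)-A(x+rw_i-z)|=O(20^{-3n})=o(r). \]
By \eqref{eq:align}, for large $n$ the two centers in \eqref{eq:bad} are aligned at the scales $\ep r$ and $\ep r/e$. This contradicts Lemma~\ref{lem:ratio}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qs}]
Part (a) follows from Section~\ref{sec:reduce} and Propositions~\ref{prop:qc} and~\ref{prop:Q}. For (b), construct $h^\circ$ and $\wt h^\circ$ independently. Their joint law is then absolutely continuous with respect to that of two independent whole-plane GFFs, and Proposition~\ref{prop:ind} applies.

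For (c), take rational disks $W_1,W_2\Subset U$ with disjoint closures. By the Markov property, a whole-plane GFF restricted to $W_1\cup W_2$ is a harmonic function plus independent zero-boundary GFFs on the two disks. So it differs on each $W_i$ by a harmonic function from a whole-plane GFF $h^i$, where $h^1$ and $h^2$ are independent. By absolute continuity and Proposition~\ref{prop:ind}, a.s.\ no $\phi$ as in the theorem sends a point of $W_1$ into $W_2$. There are countably many pairs of disks, so $\phi$ is the identity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qc}]
By Theorem~\ref{thm:qs} and continuity, it suffices to show that each nonempty open subset of $V$ contains a domain on which $\phi$ is quasisymmetric. We use Baire's theorem and a standard chaining argument; compare \cite{Vai}.

Write $d(x,y)=\wt D(\phi x,\phi y)$. For $H\in\N$, let $F_H$ be the set of $x\in V$ such that $d(x,y)\le Hd(x,w)$ whenever $D(x,y)<D(x,w)<1/H$. These sets are relatively closed and cover $V$. So the given open set contains an open $O\subseteq F_H$ for some $H$, and we may assume that $\diam_DO<1/H$. Both spaces are locally compact length spaces. Choose a domain $O_1\subseteq O$ so small that any two of its points are joined inside $O$ by a $D$-geodesic and by a $d$-geodesic.

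Let $x,y,w\in O_1$ be distinct and put $t=D(x,y)/D(x,w)$. Divide a $D$-geodesic from $x$ to $y$ into $m=\lfloor t\rfloor+1$ pieces of strictly decreasing lengths, all less than $D(x,w)$. Comparing successive pieces gives $d(x,y)\le mH^md(x,w)$.

If $t\le3^{-n}$ with $n\ge2$, take instead a $d$-geodesic from $x$ to $w$. For $1\le j\le n$, let $x_j$ be its first point with $D(x,x_j)=3^jD(x,y)$. Then $D(x,y)<D(x,x_j)<D(x_j,x_{j+1})$ for $j<n$, so $d(x,y)\le H^2d(x_j,x_{j+1})$. Summing gives $d(x,y)\le H^2d(x,w)/(n-1)$.

Thus $d(x,y)/d(x,w)$ is bounded by a locally bounded function of $t$ which tends to zero as $t\to0$. So $\phi$ is quasisymmetric on $O_1$.
\end{proof}

\appendix
\section{Recovering the Euclidean topology}\label{app}

In this appendix the fields are GFF-like. The loops of Section~\ref{sec:net} have two a.s.\ consequences.

First, a nondegenerate continuum in the Riemann sphere which meets a domain $V\subseteq U$ contains infinitely many points of $V\cap X$. Indeed, it crosses arbitrarily small rectifiable loops around one of its points.

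Second, $O\cap X$ is $D$-connected for every domain $O\subseteq U$. Each $x\in O\cap X$ is the start of a nonconstant rectifiable path in $O$, and this path meets $J_v$ whenever $x\in B_v$ and $k_v$ is large. The loops obtained from two such points are joined by a chain of neighboring loops of one large level, following a path in $O$.

\begin{lemma}\label{lem:top}
Let $V\subseteq U$ and $\wt V\subseteq\wt U$ be domains, and let $\phi\colon(V\cap X,D)\to(\wt V\cap\wt X,\wt D)$ be a homeomorphism. Then $\phi$ extends to a Euclidean homeomorphism $V_0\to\wt V_0$ between domains with $V\cap X\subseteq V_0\subseteq V$ and $\wt V\cap\wt X\subseteq\wt V_0\subseteq\wt V$. If $V$ and $\wt V$ are finitely connected, then $V\setminus V_0$ and $\wt V\setminus\wt V_0$ are finite.
\end{lemma}

\begin{proof}
Let $J\subseteq V\cap X$ be a Jordan curve for the topology of $D$. By (M1), $J$ and $\phi(J)$ are Euclidean Jordan curves. The set $V\setminus J$ has two components, which we call its sides. By the second fact above, their intersections with $X$ are the $D$-components of $(V\cap X)\setminus J$. So $\phi$ matches the sides of $J$ with the sides of $\phi(J)$, and the same holds for $\phi^{-1}$. Applying this to the preimages of small loops around $\phi(x)$ shows that $\phi$ is Euclidean continuous at each $x\in V\cap X$. Likewise $\phi^{-1}$ is Euclidean continuous on $\wt V\cap\wt X$.

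For $z\in V$, define the cluster set
\[ K(z)=\bigcap_{\ep>0}\ol{\phi(B(z,\ep)\cap V\cap X)}, \]
with closures in the Riemann sphere. It is a decreasing intersection of continua, so it is a continuum. If $y\in K(z)\cap\wt V\cap\wt X$, then $\phi^{-1}(y)=z$ by continuity. So there is at most one such $y$. By the first fact, $K(z)$ is either a single point of $\wt V$ or disjoint from $\wt V$.

Let $V_0$ be the set of $z$ for which $K(z)$ is a point of $\wt V$, and call this point $\phi(z)$. Cluster sets are upper semicontinuous, so $V_0$ is open and the extension is continuous. The set $V_0$ contains the dense connected set $V\cap X$, so it is a domain. Define $\wt V_0$ and extend $\phi^{-1}$ in the same way.

Let $z\in V_0$ and let $J$ be a small rectifiable Jordan curve around $z$. Then $\phi(z)\notin\phi(J)$, since otherwise $z\in J$ by the above. So $\phi(z)$ lies on the side of $\phi(J)$ which is matched with the inside of $J$. Shrinking $J$ shows that the cluster set of $\phi^{-1}$ at $\phi(z)$ is $\{z\}$. By symmetry, the two extensions are mutually inverse.

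Finally, two distinct points of $V\setminus V_0$ are separated by a small rectifiable Jordan curve $J$. Their cluster sets are separated by $\phi(J)\subseteq\wt V$, so they lie in different components of the complement of $\wt V$ in the sphere. This and the symmetric statement give the last claim.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AFS} M. Ang, H. Falconet and X. Sun. Volume of metric balls in Liouville quantum gravity. arXiv:2001.11467.

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin. \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}. Princeton University Press, 2009.

\bibitem{BGS} M. Bhatia, E. Gwynne and J. Sung. Area measures and branched polymers in supercritical Liouville quantum gravity. arXiv:2410.12693.

\bibitem{BS} M. Bonk and E. Saksman. Sobolev spaces and hyperbolic fillings. arXiv:1408.3642.

\bibitem{BP} M. Bourdon and H. Pajot. Cohomologie $\ell_p$ et espaces de Besov. \emph{J. Reine Angew. Math.} 558 (2003).

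\bibitem{Dev} C. Devlin VI. The coordinate change formula for the Liouville quantum gravity metric holds for all conformal maps simultaneously. arXiv:2603.04640.

\bibitem{DDDF} J. Ding, J. Dub\'edat, A. Dunlap and H. Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES} 132 (2020).

\bibitem{DG} J. Ding and E. Gwynne. Uniqueness of the critical and supercritical Liouville quantum gravity metrics. \emph{Proc. London Math. Soc.} 126 (2023). arXiv:2110.00177.

\bibitem{DGcrit} J. Ding and E. Gwynne. The critical Liouville quantum gravity metric induces the Euclidean topology. arXiv:2108.12067.

\bibitem{GMloc} E. Gwynne and J. Miller. Local metrics of the Gaussian free field. \emph{Ann. Inst. Fourier} 70 (2020).

\bibitem{GMuniq} E. Gwynne and J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223 (2021).

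\bibitem{GMcov} E. Gwynne and J. Miller. Conformal covariance of the Liouville quantum gravity metric for $\gamma\in(0,2)$. arXiv:1905.00384.

\bibitem{GMS} E. Gwynne, J. Miller and S. Sheffield. The Tutte embedding of the Poisson-Voronoi tessellation of the Brownian disk converges to $\sqrt{8/3}$-Liouville quantum gravity. arXiv:1809.02091.

\bibitem{GS} E. Gwynne and J. Sung. The Minkowski content measure for the Liouville quantum gravity metric. arXiv:2211.04701.

\bibitem{Hei} J. Heinonen. \emph{Lectures on Analysis on Metric Spaces}. Springer, 2001.

\bibitem{HK} J. Heinonen and P. Koskela. Definitions of quasiconformality. \emph{Invent. Math.} 120 (1995).

\bibitem{Kir} B. Kirchheim. Rectifiable metric spaces: local structure and regularity of the Hausdorff measure. \emph{Proc. Amer. Math. Soc.} 121 (1994).

\bibitem{MS} J. Miller and S. Sheffield. Liouville quantum gravity and the Brownian map III: the conformal structure is determined. arXiv:1608.05391.

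\bibitem{MT} J. Miller and Y. Tian. Quasisymmetric rigidity of the Brownian sphere. arXiv:2606.10973.

\bibitem{Pfe} J. Pfeffer. Weak Liouville quantum gravity metrics with matter central charge $\mathbf c\in(-\infty,25)$. arXiv:2104.04020.

\bibitem{Vai} J. V\"ais\"al\"a. The free quasiworld. \emph{Banach Center Publ.} 48 (1999).

\end{thebibliography}
\end{document}
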